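\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\X}{\mathfrak X}

\begin{document}

\title[Unavoidable distortion of embeddings of RAAGs]
{Unavoidable distortion of embeddings\\ between RAAGs and into braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A(\Gamma)$ be the right-angled Artin group on a finite graph $\Gamma$.
We construct graphs $\Gamma$ and $\Lambda$ such that $A(\Gamma)$ embeds in
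$A(\Lambda)$, but the distortion of \emph{every} embedding grows faster than
every computable function. Thus embeddability between right-angled Artin groups
does not imply the existence of a quasi-isometric group embedding, and every
copy of $A(\Gamma)$ in $A(\Lambda)$ has unsolvable membership problem.
We also show that each braid group on sufficiently many strands, and each
mapping class group of sufficiently large complexity, contains a right-angled
Artin group all of whose embeddings into it are distorted in the same way.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is the work of E.-K.~Lee and S.-J.~Lee
\cite{LL16}. Following S.-h.~Kim and T.~Koberda \cite{KK15}, they study
homomorphisms between right-angled Artin groups (RAAGs) that send each generator
to a product of commuting generators. They give a path lifting criterion for
such a map to be a quasi-isometric group embedding, and use it to bound the
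size of an anti-tree group, hence of a braid group, in which a given RAAG is
undistorted.

There are two questions here: whether a RAAG embeds in a given group, and
whether it embeds without distortion. As far as we know, no RAAG, braid group or
mapping class group was known for which the answers differ.
We show that they can differ by more than any computable amount.

\subsection{Right-angled Artin groups and distortion}

The group $A(\Gamma)$ is generated by the vertices of a finite simplicial graph
$\Gamma$, two generators commuting when they are adjacent. (The group called
$G(\Gamma)$ in \cite{LL16} is the RAAG on the complement graph.)
The \emph{distortion} of an injective homomorphism $\psi:A\to H$ between
finitely generated groups is
$$\Dist_\psi(N)=\max\{\,\|g\| : g\in A,\ \|\psi(g)\|\leqslant N\,\},$$
where $\|\cdot\|$ denotes word length. It is bounded by a linear function
exactly when $\psi$ is a quasi-isometric group embedding.
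Call a function \emph{dominant} if it eventually exceeds every computable
function, and call $\psi$ \emph{wild} if $\Dist_\psi$ is dominant.
Wildness does not depend on the generating sets.

\subsection{Undistorted embeddings of RAAGs}

If one two-dimensional RAAG embeds in another, then it also has an undistorted
embedding \cite[Corollary 1.15]{KK13}; see also \cite{BBP26}.
Suitable powers of mapping classes generate RAAGs \cite{Kob12}, and these are
undistorted \cite{CLM12,Run21}. Every RAAG is undistorted in some pure braid
group \cite{KK15,LL16}. J.~Crisp and B.~Wiest \cite[\S2]{CW07} raised the problem
of understanding which pure braid groups and mapping class groups admit an
embedding, or a quasi-isometric embedding, of a given RAAG.

Individual embeddings can of course be distorted. For instance, the embedding
$\phi_{4,3}^*$ of \cite{LL16} maps the free group $\langle v,e_1,e_2\rangle$
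to the RAAG on the path $(e_1,x_1,x_2,e_2)$ by $v\mapsto x_1x_2$, and it sends
$(v^ke_1v^{-k}e_2)^k$ to $x_2^k(e_1e_2)^kx_2^{-k}$.
Recently I.~Kazachkov \cite{Kaz26} found a finitely generated free subgroup of
the pentagon RAAG with unsolvable membership problem. In both examples the
distortion disappears when the embedding is changed.

\subsection{Our results}

In our examples no change of embedding helps.

\smallskip
\noindent\textbf{Theorem~\ref{main:raag}.}
\emph{There are finite graphs $\Gamma$ and $\Lambda$ such that $A(\Gamma)$ embeds
in $A(\Lambda)$ and every embedding $A(\Gamma)\to A(\Lambda)$ is wild.}
\smallskip

Let $S$ be a connected orientable surface of genus $g$ with $p$ punctures,
and put $\xi(S)=3g-3+p$.

\smallskip
\noindent\textbf{Theorem~\ref{main:mcg}.}
\emph{There is a constant $\xi_0$ such that, whenever $\xi(S)\geqslant\xi_0$, some
RAAG embeds in $\Mod(S)$ and all of its embeddings into $\Mod(S)$ are wild.}

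\smallskip
\noindent\textbf{Theorem~\ref{main:braid}.}
\emph{For each $n\geqslant\xi_0+2$, some RAAG embeds in the braid group $B_n$ and
all of its embeddings into $B_n$ are wild.}
\smallskip

The same holds for the pure braid group, so the two versions of the Crisp--Wiest
problem have different answers. In each of the three theorems, \emph{every} copy
of the RAAG has unsolvable membership problem, and so is neither separable nor a
virtual retract (Corollary~\ref{cor:member}).

The proofs have two parts. In \S\ref{sec:guard} we build an injective
homomorphism $\phi$ that sends generators to products of commuting generators.
Its injectivity is a statement about lifting words to paths in the
configuration graph of a machine. The machine is designed so that its long
computations persist when the exponents in these products are replaced by
\emph{arbitrary} nonzero integers.
In \S\ref{sec:frame} we enlarge both groups by a rigid \emph{frame}, which
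forces every embedding to agree with $\phi$ up to conjugation and exponents.

We end the introduction with two remarks.

\begin{remark}
Encoding a counter machine by residue classes goes back to Conway \cite{Con72}.
Kazachkov \cite{Kaz26} uses this encoding, together with a generator that
centralizes a standard subgroup, and our generator $f$ plays the same role.
His subgroup depends on particular exponents; most of \S\ref{ssec:machine}
serves to remove such dependence. For trace monoids, maps like $\phi$ were used
to encode computations by Kunc \cite{Kun04}. Locating the image of a generator by
intersecting abelian subgroups of maximal rank is an idea of \cite{KK14,AS13}.
\end{remark}

\begin{remark}
Our results concern homomorphisms. We do not know whether
$A(\Gamma)\leqslant A(\Lambda)$ always implies the existence of a quasi-isometric
embedding of the underlying metric spaces. We have not tried to minimize
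$\xi_0$ or the dimension of $A(\Lambda)$.
\end{remark}

\section{Preliminaries}

For a set $U$ of vertices, $A(U)$ is the subgroup generated by $U$. It is a
retract, by killing the other vertices. The star $\St(v)$ consists of $v$ and
its neighbours. We use the following standard facts.

\begin{itemize}
\item[(A1)] Any word can be turned into a reduced (that is, shortest) word by
interchanging adjacent commuting letters and deleting adjacent inverse letters.

\item[(A2)] By Servatius' centralizer theorem \cite{Ser89}, the centralizer of a
cyclically reduced $g\ne1$ is
$\langle g_1\rangle\times\dots\times\langle g_k\rangle\times A(U)$.
Here the $g_i$ are nontrivial, and their supports and $U$ are pairwise disjoint and
completely joined to one another. By induction on the number of vertices, every
abelian subgroup is conjugate into a product
$\langle g_1\rangle\times\dots\times\langle g_l\rangle$ with pairwise disjoint,
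completely joined supports. If the support $T$ of $g$ is a clique, then the
centralizer of $g$ is $A(\bigcap_{t\in T}\St(t))$.

\item[(A3)] The cosets $gA(U)$ are convex in the universal cover of the Salvetti
complex. Disjoint convex subcomplexes are separated by a hyperplane, and finitely
many pairwise intersecting ones have a common vertex. The generator $z$ and the
element $gzg^{-1}$ are the same for all edges $(g,gz)$ dual to a given hyperplane.

\item[(A4)] A homomorphism $G_1*_CG_2\to H_1*_DH_2$ that restricts to injections
$G_i\to H_i$ is injective if the preimage of $D$ in each $G_i$ is $C$.
\end{itemize}

A \emph{power map} is an endomorphism $\theta$ of a RAAG sending each generator
to a nonzero power of itself. It preserves reduced words, so it is injective and
$\|\theta(g)\|\geqslant\|g\|$. Hence $\psi$ is wild if $\psi\circ\theta$ is wild.
Wildness is also unaffected by automorphisms of the target.

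We need an elementary fact about graphs.

\begin{lemma}\label{lem:sink}
Orient the edges of a graph so that each vertex has at most one outgoing edge.
If a vertex $o$ has none, then its component is a tree whose edges all point
towards $o$.
\end{lemma}

\begin{proof}
The set of vertices whose forward path reaches $o$ is closed under adjacency.
Any cycle is a directed cycle, so its vertices do not reach $o$.
\end{proof}

A \emph{residue machine} consists of a finite set $Q$ of states, a halting state
$h\in Q$, a modulus $M\geqslant2$, and a step map on $(Q\setminus h)\times\Z$ of the form
$$(q,\,Mk+i)\longmapsto(q_i,\,\lambda_{q,i}k+\kappa_{q,i})
\qquad(0\leqslant i<M,\ k\in\Z),$$
with $q_i\in Q$ and $\lambda_{q,i},\kappa_{q,i}\in\Z$.

\begin{lemma}\label{lem:residue}
There are a residue machine and a state $q_{\rm in}$ for which the following
function is dominant: $T(N)$ is the largest number of steps taken from
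$(q_{\rm in},m)$ to $(h,0)$, over those $0\leqslant m\leqslant N$ for which $(h,0)$ is reached.
\end{lemma}

\begin{proof}
Take a counter machine \cite{Min67} which, given $2^i(2j+1)$ in its first counter,
computes in some counter the value at $j$ of the $i$-th partial computable
function, and then empties all counters and stops. Encode the counters as the
exponents of the first few primes in an integer $m$, and let $M$ be the product of
these primes. Incrementing, testing and decrementing a counter become steps of
the required form. Add a last step $m\mapsto m-1$ into the state $h$.

Let $F$ be computable and increasing, and let $i$ be an index of
$j\mapsto F(2^{j^2})$. The input $m_j=2^{2^i(2j+1)}$ takes at least $F(2^{j^2})$
steps, and $m_{j+1}\leqslant2^{j^2}$ for large $j$. So $T(N)\geqslant F(N)$ whenever
$m_j\leqslant N<m_{j+1}$ and $j$ is large.
\end{proof}

Finally we list what we need about surfaces with $\xi(S)\geqslant4$.
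Curves are essential, simple, closed and taken up to isotopy.
We write $\mathcal C(S)$ for the curve complex and $T_\gamma$ for a Dehn twist.

\begin{itemize}
\item[(S1)] High powers of the twists about finitely many distinct curves
generate the RAAG on the disjointness graph of these curves \cite{Kob12}.

\item[(S2)] An abelian subgroup of $\Mod(S)$ is virtually contained in a free
abelian group of rank at most $\xi(S)$, generated by the twists about the curves of
a multicurve and by pseudo-Anosov maps on some complementary components
\cite{BLM83}. Consequently an abelian subgroup of rank $\xi(S)$ contains a nonzero
power of $T_\gamma$ for each curve $\gamma$ in the canonical reduction system of
any of its elements.

\item[(S3)] Let $\eta$ be pseudo-Anosov on a subsurface $\Sigma$ of complexity at
least two, and let the curves $\gamma,\delta$ cut $\Sigma$. Then $\eta^k(\gamma)$
intersects $\delta$ for large $k$. If both lie in $\Sigma$, then $\eta^k(\gamma)$ and
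$\delta$ fill $\Sigma$ for large $k$ \cite{MM99,MM00}.

\item[(S4)] $\mathcal C(S)$ is an increasing union of finite subcomplexes $\X$ that
have trivial pointwise stabilizer in the extended mapping class group and are
\emph{rigid}: each locally injective simplicial map $\X\to\mathcal C(S)$ is the
restriction of an extended mapping class \cite[Theorem 1.1]{AL16}.

\item[(S5)] Every metric sphere in the curve graph spans a connected subgraph
\cite[Theorem 1.1]{Wri23}. Hence the complement of every ball is connected.
\end{itemize}

\section{Guarded systems and embedding between RAAGs}\label{sec:guard}

\subsection{Guarded systems and path lifting}

\begin{definition}
A \emph{guarded system} consists of a finite set $R$ of \emph{registers} and a finite
set $L$ of \emph{letters}, partitioned into \emph{classes}. Each letter $a$ has a
nonzero vector $e_a\in\Z^R$, with support $S(a)$, and a nonempty \emph{guard}
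$G(a)\subseteq R$. We require $G(a)\cap S(b)=\emptyset$ whenever $a$ and $b$
lie in the same class, including $a=b$.
\end{definition}

Let $A_L$ be the RAAG on $L$ in which two letters commute exactly when they lie
in the same class. A letter $a$ is \emph{allowed} at $p\in\Z^R$ if $p$ vanishes on $G(a)$.
The \emph{configuration graph} $\mathcal U$ has vertex set $\Z^R$ and an edge labelled
$a$ from $p$ to $p+e_a$ whenever $a$ is allowed at $p$. In that case $a$ is allowed
on all of $p+\Z e_a$, which we call an \emph{$a$-line}.

The system is \emph{acyclic} if every closed path at $0$ has trivial label in $A_L$.
Then each vertex $p$ in the component of $0$ determines an element $g_p\in A_L$, the
label of any path from $0$ to $p$. We put
$$\delta(N)=\max\{\,\|g_p\|:|p|_1\leqslant N\,\}.$$
The \emph{incidence graph} is the bipartite graph joining each letter $a$ to the
registers in $S(a)$.

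We associate two RAAGs with the system. The first is
$A(\Gamma_0)=A_L*\langle f\rangle$. The second, $A(\Lambda_0)$, has the generators
$$x_r\quad(r\in R),\qquad [a,r]\quad(a\in L,\ r\in G(a)),\qquad f.$$
We call the generators $[a,r]$ \emph{blockers}. All pairs of generators commute
\emph{except} the following:
\begin{itemize}
\item $f$ and $x_r$;
\item $[a,r]$ and $x_r$;
\item $[a,r]$ and $[b,r']$, when $a$ and $b$ lie in different classes.
\end{itemize}
Write $x^p=\prod_r x_r^{p(r)}$, and let $E$ be the subgroup generated by the blockers.
Define cliques of $\Lambda_0$ by
$$K_f=\{f\},\qquad K_a=\{[a,r]:r\in G(a)\}\cup\{x_r:r\in S(a)\}.$$
If $a$ and $b$ lie in the same class, then $K_a\cup K_b$ is a clique.
So any choice of an element of $A(K_v)$ for each vertex $v$ of $\Gamma_0$ defines a
homomorphism $A(\Gamma_0)\to A(\Lambda_0)$. We call it \emph{full} if each chosen
element has nonzero exponent at every vertex of its clique. One full
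homomorphism is
$$\phi(f)=f,\qquad\phi(a)=x^{e_a}\prod_{r\in G(a)}[a,r].$$

\begin{lemma}\label{lem:inj}
If the system is acyclic, then $\phi$ is injective and
$\phi^{-1}(A(K_v))=\langle v\rangle$ for each vertex $v$ of $\Gamma_0$.
\end{lemma}

\begin{proof}
Any choice of one blocker for each letter generates a copy of $A_L$.
The retraction onto this copy sends $\phi(g)$ to the copy of $g$, for $g\in A_L$.

\medskip\noindent\emph{Claim.}
\emph{If $g=a_1^{\epsilon_1}\cdots a_k^{\epsilon_k}$ is a reduced word in $A_L$ and
$\phi(g)\in E$, then this word lifts to a closed path at $0$ in $\mathcal U$.}
\medskip

Put $p_j=\sum_{i\leqslant j}\epsilon_ie_{a_i}$. Abelianizing gives $p_k=0$.
Fix $j$ and $r\in G(a_j)$; we must show that $p_{j-1}(r)=0$.
Choose one blocker for each letter, taking $[a_j,r]$ for $a_j$, and retract the word
$\phi(g)$ onto the subgroup generated by these blockers and $x_r$.
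Reduce the result as in (A1). No blocker is ever deleted, because the blockers
spell a reduced word. Every $x_r^{\pm1}$ is deleted, because $\phi(g)\in E$.
No $x_r^{\pm1}$ can pass the blocker that came from the $j$-th letter. So the
exponent sum of $x_r$ to the left of this blocker is zero. That sum is $p_{j-1}(r)$,
which proves the claim.

By acyclicity, $\phi(g)\in E$ forces $g=1$ for $g\in A_L$. Let $B$ be generated by the
blockers and the $x_r$. Then $A(\Lambda_0)=B*_E(E\times\langle f\rangle)$,
so $\phi$ is injective by (A4). This also settles the case $v=f$.

Suppose $\phi(g)\in A(K_a)$. Killing $f$ commutes with $\phi$, so injectivity gives
$g\in A_L$. Retracting onto a copy of $A_L$ now gives $g\in\langle a\rangle$.
\end{proof}

The next lemma is the reason for caring about the incidence graph.

\begin{lemma}\label{lem:full}
Suppose that the system is acyclic and its incidence graph is a tree.
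For every full homomorphism $\psi_0$ there is a constant $C$ with the following
property. For each $p$ in the component of $0$, some conjugate $g$ of $f$ satisfies
$$\|g\|\geqslant\|g_p\|\quad\text{and}\quad\|\psi_0(g)\|\leqslant C(|p|_1+1).$$
\end{lemma}

\begin{proof}
Write $\psi_0(f)=f^\nu$ and $\psi_0(a)=E_a\,x^{\mu_a}$, where $E_a$ is a product of
powers of the blockers $[a,r]$, and $\mu_a$ has support $S(a)$.
There are nonzero integers $k_a$ and $l_r$ with
$$k_a\,\mu_a(r)=l_r\,e_a(r)\qquad\text{for all }a\in L,\ r\in R.$$
Indeed, there is one equation for each edge of the incidence tree, so we can solve
them successively over $\mathbb Q$ and then clear denominators.

Let $\theta$ be the power map $a\mapsto a^{k_a}$, and let $lp$ be the vector
$(l_r\,p(r))_r$. Then $\psi_0\theta(a)=E_a^{k_a}x^{le_a}$.
If $a$ is allowed at $p'$, then $x^{lp'}$ commutes with $E_a$.
Induction along a path from $0$ to $p$ therefore gives
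$\psi_0\theta(g_p)=w\,x^{lp}$ with $w\in E$.
Put $g=\theta(g_p)^{-1}f\,\theta(g_p)$. Then $\|g\|\geqslant2\|g_p\|+1$.
Since $f$ centralizes $E$, we have $\psi_0(g)=x^{-lp}f^\nu x^{lp}$.
\end{proof}

\subsection{A system whose incidence graph is a tree}\label{ssec:machine}

\begin{proposition}\label{prop:system}
There is an acyclic guarded system whose incidence graph is a tree and whose
function $\delta$ is dominant.
\end{proposition}

Fix the machine of Lemma~\ref{lem:residue}. We convert it in three steps, each of
which preserves the fact that the configurations connected to the halting one form
a tree.

\medskip\noindent\textbf{Step 1: two counters with zero tests.}
Let $V$ consist of the states $q\in Q$ and the pairs $(q,i)$ with $q\ne h$ and
$0\leqslant i<M$. We use two integer counters $c,d$, and the following \emph{rules} for
each such pair.
$$
\begin{array}{cccc}
&\text{source}\to\text{target}&\text{displacement}&\text{tested counter}\\ \hline
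(1)&q\to q&(-M,1)&\text{none}\\
(2)&q\to(q,i)&(-i,0)&c\\
(3)&(q,i)\to(q,i)&(\lambda_{q,i},-1)&\text{none}\\
(4)&(q,i)\to q_i&(\kappa_{q,i},0)&d
\end{array}
$$
Rule (1) is taken only once for each $q$.
Let $\mathcal G$ be the graph on $V\times\Z^2$ in which a rule $v\to v'$ with
displacement $\Delta$ joins $(v,c,d)$ to $(v',(c,d)+\Delta)$, provided that its tested
counter is zero at the second vertex.

\begin{lemma}\label{lem:G}
The component of $(h,0,0)$ in $\mathcal G$ is a tree. If $(q_{\rm in},m)$ reaches
$(h,0)$ in $t$ steps, then $(q_{\rm in},m,0)$ lies in this tree, at distance at least
$t$ from $(h,0,0)$.
\end{lemma}

\begin{proof}
Orient edges of types (2) and (4) from source to target.
The edges of type (1) form lines. Each line is left by exactly one edge of type (2),
at its point with $0\leqslant c<M$. Likewise each line of type (3) is left by exactly one
edge of type (4), at its point with $d=0$. Orient every line towards its exit.
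Lemma~\ref{lem:sink} now applies. The forward path from $(q,Mk+i,0)$ passes through
$$(q,i,k),\qquad((q,i),0,k),\qquad((q,i),\lambda_{q,i}k,0),\qquad
(q_i,\lambda_{q,i}k+\kappa_{q,i},0),$$
so it follows the machine.
\end{proof}

\noindent\textbf{Step 2: free moves and linear tests.}
We now use five integer variables $z=(c,c',d,d',u)$, a parameter $n$, and the eight
linear \emph{forms}
$$c,\quad c',\quad d,\quad d',\quad u,\quad u-n,\quad
\ell_c=c+u-c',\quad\ell_d=d+u-d'.$$
A \emph{program} is a finite graph without loops, whose vertices and edges we call
\emph{nodes} and \emph{links}. Each node has at most one \emph{free} variable, and each
link carries a set of forms. For $n\ne0$, the program defines a graph $\mathcal P_n$ on
the pairs (node,\,$z$). At a node one may change its free variable by $\pm1$.
One may cross a link in either direction, keeping $z$ fixed, if all its forms vanish.

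An \emph{assignment} $[y:\ell]$ is a node with free variable $y$, followed by a link
carrying the form $\ell$, in which $y$ has coefficient $\pm1$. Its effect is to give $y$
the unique value for which $\ell=0$.
Call $z$ \emph{clean} if $u=\ell_c=\ell_d=0$. On clean data, the sequences
\begin{gather*}
[u:u-n],\quad[c':\ell_c],\quad[u:u],\quad[c:\ell_c],\\
[u:u-n],\quad[c:\ell_c],\quad[u:u],\quad[c':\ell_c]
\end{gather*}
add $n$ and $-n$ respectively to both $c$ and $c'$, and return clean data.
There are similar sequences for $d$.

Our program has the elements of $V$ as \emph{main} nodes, with no free variable.
For each rule $v\to v'$ with displacement $\Delta$, we join $v$ to $v'$ by a chain of new
assignments. The chain starts with $[u:u]$ and continues with sequences as above that
add $n\Delta$ to $(c,d)$. The link from $v$ into the chain carries $u,\ell_c,\ell_d$.
The last link carries, besides its own form, the forms $u,\ell_c,\ell_d$ and the counter
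tested by the rule, if any.

\begin{lemma}\label{lem:P}
For $n\ne0$, the component of $(h,0)$ in $\mathcal P_n$ is a tree.
It is obtained from the tree of Lemma~\ref{lem:G}, with counters multiplied by $n$, by
replacing edges with trees and attaching further trees.
\end{lemma}

\begin{proof}
A vertex over a main node is isolated unless it is clean.
Delete all vertices over main nodes. Orient each remaining line towards the point
where its assignment is completed, and orient links forwards.
By Lemma~\ref{lem:sink}, every component is a tree with a unique terminal vertex, which
lies over the last node of a chain.

Only the terminal vertex can have an exit edge to the target of the rule.
An entrance edge from the source has clean data, and the terminal data are then
obtained by adding $n\Delta$ to $(c,d)$ and to $(c',d')$. So each component has at most
one entrance. A component with an exit has clean terminal data, hence also has an
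entrance. The components with both correspond exactly to applications of the rules,
with displacements multiplied by $n$.
\end{proof}

\noindent\textbf{Step 3: two tokens.}
The program has cycles, which the incidence graph must not inherit.
We record the position in the program by two tokens, each moving on a star and
guarding the moves of the other.

There is a register for each of the eight forms. There are also \emph{control
registers} $\alpha_*$, $\beta_*$, $\alpha_q$ for each node $q$, and $\beta_\tau$ for each
link $\tau$. The letters are as follows, where a register also denotes its basis vector.

\begin{itemize}
\item For each node $q$, a letter $a_q$ with vector $\alpha_q-\alpha_*$.
Its guard consists of $\beta_*$, all $\alpha_{q'}$ with $q'\ne q$, and all $\beta_\tau$ with
$\tau$ not incident to $q$.

\item For each link $\tau$, a letter $b_\tau$ with vector $\beta_\tau-\beta_*$.
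Its guard consists of $\alpha_*$, all $\beta_{\tau'}$ with $\tau'\ne\tau$, all $\alpha_q$ with $q$
not an end of $\tau$, and the forms carried by $\tau$.

\item For each of the five variables $y$, a \emph{data letter} $y$.
Its vector lists the coefficients of $y$ in the eight forms.
Its guard consists of $\alpha_*$, all $\beta_\tau$, and all $\alpha_q$ such that $y$ is not free at $q$.

\item A letter $s$ with vector $\alpha_h+\beta_*$ plus the coefficients of $n$ in the forms.
Its guard is the complement of its support.
\end{itemize}
The data letters form one class, and every other letter is a class by itself.
This is a guarded system.

\begin{proof}[Proof of Proposition~\ref{prop:system}]
The letters $a_q$ and their registers form a subdivided star in the incidence graph,
and so do the letters $b_\tau$. The data letters and the forms span a tree: the form
$\ell_c$ meets $c,u,c'$, the form $\ell_d$ meets $d,u,d'$, and every other form meets a single
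data letter. The letter $s$ meets each of these three trees once. So the incidence
graph is a tree.

Consider a vertex in the component of $0$. Its $\alpha$-registers and its
$\beta$-registers have the same sum $n$, which only $s$ changes. The remaining registers
hold the values of the forms at $(z,n)$, for a unique $z\in\Z^5$.
It follows that $s$ is allowed only at the points $ne_s$. Thus the component of $0$
consists of one $s$-line, with a graph $\mathcal U_n$ attached at each point $ne_s$.

\emph{Suppose $n\ne0$.} Say that a vertex is \emph{in position} $\langle q,*\rangle$,
$\langle q,\tau\rangle$ or $\langle *,\tau\rangle$ if the indicated $\alpha$-register and
$\beta$-register both hold $n$, and the other control registers vanish.
The point $ne_s$ is in position $\langle h,*\rangle$, with $z=0$.
Ignoring $s$, the guards give the following.
\begin{itemize}
\item In position $\langle q,*\rangle$, the allowed letters are the free variable of $q$ and
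the $b_\tau$ for the links $\tau$ at $q$ whose forms vanish.
\item Such a $b_\tau$-line passes through position $\langle q,\tau\rangle$, where exactly
$b_\tau$ and $a_q$ are allowed. At all its vertices other than these two,
$\beta_*$ and $\beta_\tau$ are nonzero, so only $b_\tau$ is allowed.
\item The $a_q$-line through $\langle q,\tau\rangle$ passes through $\langle *,\tau\rangle$, where
exactly $a_q$ and $a_{q'}$ are allowed, $q'$ being the other end of $\tau$.
At all its vertices other than these two, $\alpha_*$ and $\alpha_q$ are nonzero, so only
$a_q$ is allowed.
\end{itemize}
Hence $\mathcal U_n$ is the component of $(h,0)$ in $\mathcal P_n$, with each edge that crosses a
link replaced by a chain of four lines, labelled $b_\tau,a_q,a_{q'},b_\tau$.
By Lemma~\ref{lem:P} it is a tree. At most one data letter is allowed at each of its vertices.

\emph{Suppose $n=0$.} When the control registers vanish, all data letters are allowed.
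They span a standard grid $\Z^5$. Some $a_q$-lines and $b_\tau$-lines pass through each
point of the grid. At any other vertex of such a line, both registers of its letter
are nonzero, and no other letter is allowed. So $\mathcal U_0$ is the grid with lines attached.

After backtracks are removed, a closed path at $0$ therefore lies in the grid.
Its label is trivial because the data letters commute. So the system is acyclic.

Finally, let $(q_{\rm in},m)$ reach $(h,0)$ in $t$ steps, with $m\geqslant0$.
Let $p\in\mathcal U_1$ be the vertex in position $\langle q_{\rm in},*\rangle$ with
$z=(m,m,0,0,0)$. Then $|p|_1=2m+3$.
Follow $s$ and then the geodesic to $p$ in the tree $\mathcal U_1$. This path has length at
least $t$. Consecutive letters of its label that lie in the same class are equal and
have the same sign, so the label is reduced. Thus $\delta(2N+3)\geqslant T(N)$, and
$\delta$ is dominant.
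\end{proof}

From now on $\Gamma_0$, $\Lambda_0$, $K_v$ and $\phi$ come from this system.

\section{Frames and unavoidable distortion}\label{sec:frame}

\subsection{Frames}

Let $W$ be the following set of indices. Each $w\in W$ comes with a set $J(w)$ of
vertices of $\Gamma_0$ and a clique $K(w)$ of $\Lambda_0$.
\begin{itemize}
\item For each vertex $v$ of $\Gamma_0$ there are two indices $w_v,w_v'$, both with
$J=\{v\}$ and $K=K_v$.
\item For each $v$ and each $x\in K_v$ there is an index $w_{v,x}$, with
$J=\emptyset$ and $K=K_v\setminus x$.
\end{itemize}
By Lemma~\ref{lem:inj} and the fullness of $\phi$,
\begin{equation}\label{eq:pre}
\phi^{-1}(A(K(w)))=A(J(w))\qquad\text{for all }w\in W.
\end{equation}

\begin{definition}
A \emph{frame} is a finite graph $\Phi$ with disjoint nonempty cliques $Y_w$ $(w\in W)$,
no two of which are joined by an edge. It determines two graphs.
The graph $\Gamma$ is obtained from $\Gamma_0\sqcup\Phi$ by joining each $Y_w$ completely to $J(w)$.
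The graph $\Lambda$ is obtained from $\Lambda_0\sqcup\Phi$ by joining each $Y_w$ completely to $K(w)$.
\end{definition}

\begin{lemma}\label{lem:frame-inj}
For any frame, extending $\phi$ by the identity on $\Phi$ gives an embedding
$A(\Gamma)\to A(\Lambda)$.
\end{lemma}

\begin{proof}
Add the cliques $Y_w$ one at a time. Each step amalgamates the source with
$A(J(w))\times A(Y_w)$ over $A(J(w))$, and the target with $A(K(w))\times A(Y_w)$ over $A(K(w))$.
Suppose the map built so far is injective and sends $g$ into $A(K(w))$.
Killing the cliques already added commutes with this map, so $g\in A(\Gamma_0)$.
Then $g\in A(J(w))$ by \eqref{eq:pre}. So the next map is injective by (A4).

At the end, amalgamate both sides with $A(\Phi)$ over $A(\bigcup_wY_w)$.
The map is injective and is the identity on this subgroup, so (A4) applies again.
\end{proof}

\begin{lemma}\label{lem:pin}
Let $\psi:A(\Gamma)\to H$ be an embedding into a finitely generated group.
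Suppose that there is a homomorphism $\iota:A(\Lambda)\to H$ with
$$\psi(A(Y_w))\leqslant\iota(A(Y_w))\quad(w\in W),\qquad
\psi(v)\in\iota(A(K_v))\quad(v\in\Gamma_0).$$
Then $\psi$ is wild. This remains true if only conjugates of $f$ are counted in $\Dist_\psi$.
\end{lemma}

\begin{proof}
Choose $\psi_0(v)\in A(K_v)$ with $\iota\psi_0(v)=\psi(v)$.
If the exponent of $x\in K_v$ in $\psi_0(v)$ were zero, then $\psi(v)$ would commute with
$\psi(A(Y_{w_{v,x}}))$. This contradicts injectivity, since $v$ is not adjacent to
$Y_{w_{v,x}}$. So $\psi_0$ is full.
The map $\iota$ is Lipschitz, and $A(\Gamma_0)$ is isometrically embedded in $A(\Gamma)$.
Lemma~\ref{lem:full} gives $\Dist_\psi(C'(N+1))\geqslant\delta(N)$ for some constant $C'$.
\end{proof}

It remains to find frames for which every embedding can be brought into this form.

\subsection{Embedding into RAAGs}

\begin{theorem}\label{main:raag}
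There are finite graphs $\Gamma$ and $\Lambda$ such that $A(\Gamma)$ embeds
in $A(\Lambda)$ and every embedding $A(\Gamma)\to A(\Lambda)$ is wild.
\end{theorem}

\begin{proof}
Let $N=3|W|\geqslant6$, and let $\Theta$ be the square grid on $(\Z/N)^2$.
Identify $W$ with the set of vertices $(3i,0)$. Put $m=N^2$ and $k=6m+|V(\Lambda_0)|$.
For the vertices $y$ of $\Theta$, take disjoint \emph{blocks} $Y_y$ of pairwise distinct
sizes in $[m,2m)$. For each edge $e=\{y,y'\}$ take a further set $U_e$ such that
$$C_e=Y_y\cup Y_{y'}\cup U_e$$
has $k$ elements. Thus $|U_e|>2m$.
Let $\Phi$ be the union of the complete graphs on the sets $C_e$. This is a frame, so
$A(\Gamma)$ embeds in $A(\Lambda)$ by Lemma~\ref{lem:frame-inj}.

All vertices of $Y_y$ have the same star in $\Lambda$, which we denote by $\St(y)$.
All vertices of $U_e$ have star $C_e$. A clique meeting $\Lambda_0$ has fewer than
$|V(\Lambda_0)|+2m$ vertices. Since $\Theta$ has no triangles, the $C_e$ are the largest
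cliques of $\Lambda$. Two of them share fewer than $2m$ vertices.

Let $\psi:A(\Gamma)\to A(\Lambda)$ be any embedding, and put
$$X_y=\{\,g\in A(\Lambda): g^{-1}\psi(A(Y_y))g\leqslant A(Y_y)\,\}.$$

\medskip\noindent\emph{Claim 1.}
\emph{Each $X_y$ is a left coset of $A(\St(y))$, and $X_y\cap X_{y'}\ne\emptyset$ when $y$ and $y'$
are adjacent.}
\medskip

By (A2), the group $\psi(A(C_e))\cong\Z^k$ is conjugate into a product of at least $k$
cyclic groups with disjoint, completely joined supports. Choosing one vertex from each
support gives a clique, so there are exactly $k$ supports. Each is a single vertex, since
otherwise two $k$-cliques would share $k-1$ vertices. Hence $\psi(A(C_e))$ has finite
index in $g_eA(C_{\bar e})g_e^{-1}$ for some element $g_e$ and edge $\bar e$.

Let $e$ and $e'$ be distinct edges at $y$. Since $A(C_e)\cap A(C_{e'})=A(Y_y)$, the group
$\psi(A(Y_y))$ has finite index in
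$$I=g_eA(C_{\bar e})g_e^{-1}\cap g_{e'}A(C_{\bar e'})g_{e'}^{-1}.$$
Conjugate elements supported on cliques are equal, as one sees by abelianizing.
Together with (A2), this gives $I=g_eA(T)g_e^{-1}$, where
$$T=\{\,t\in C_{\bar e}\cap C_{\bar e'}:g_e^{-1}g_{e'}\in A(\St(t))\,\}.$$
The set $T$ is a union of blocks and possibly $U_{\bar e}$, and it has $|Y_y|$ elements.
The choice of sizes forces $T=Y_y$. So $g_e\in X_y$ for every edge $e$ at $y$.

If $g,g'\in X_y$, then $g^{-1}g'$ centralizes a nontrivial element of $A(Y_y)$, and so lies
in $A(\St(y))$. Conversely $A(\St(y))$ centralizes $A(Y_y)$. This proves Claim 1.

\medskip\noindent\emph{Claim 2.}
\emph{The cosets $X_y$ have a common element.}
\medskip

Let $\mathfrak h$ be a hyperplane, dual to edges labelled $z$, and let $D$ be the set of
$y$ such that $\mathfrak h$ crosses $X_y$. It suffices to show that $\Theta\setminus D$ is connected.
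Indeed, by Claim 1 all $X_y$ with $y\notin D$ then lie on one side of $\mathfrak h$, and (A3) applies.

If $y\in D$, then $z\in\St(y)$. So $D\subseteq W$ if $z\in\Lambda_0$, and $D\subseteq e$ if $z\in U_e$.
In both cases $\Theta\setminus D$ is connected. If $z\in Y_{y_0}$, then $D$ is contained in the closed
neighbourhood of $y_0$. In this case $\Theta\setminus D$ is connected unless $D$ consists exactly of
the four neighbours of $y_0$. Suppose that it does.

Let $y,y'$ be the neighbours $y_0\pm(0,1)$. They are not both in $W$, so
$\St(y)\cap\St(y')=Y_{y_0}$. Put $Z_y=gA(\St(y))g^{-1}$ for $g\in X_y$, and define $Z_{y'}$ likewise.
Let $(g_1,g_1z)$ be an edge dual to $\mathfrak h$, and let $g_0\in X_{y_0}$. Put
$$\zeta_1=g_1zg_1^{-1},\qquad\zeta_0=g_0zg_0^{-1}.$$
Then $\zeta_1\in Z_y\cap Z_{y'}$, because $\mathfrak h$ crosses both cosets.
The element $\zeta_0$ does not depend on $g_0$, and $X_{y_0}$ meets both cosets.
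So $\zeta_0\in Z_y\cap Z_{y'}$ as well.

The retraction onto $A(\St(y))$ is injective on $Z_y$ and maps $Z_{y'}$ into a conjugate of
$A(Y_{y_0})$. Abelianization is injective on that conjugate, so $\zeta_0=\zeta_1$.
Hence $g_0^{-1}g_1\in A(\St(z))$, and the edge $(g_1,g_1z)$ lies in $X_{y_0}$.
Thus $y_0\in D$, a contradiction. This proves Claim 2.

\medskip
After conjugating $\psi$, we have $\psi(A(Y_y))\leqslant A(Y_y)$ for all $y$.
For $v\in\Gamma_0$, the element $\psi(v)$ then centralizes nontrivial elements of
$A(Y_{w_v})$ and $A(Y_{w_v'})$. The vertices $w_v$ and $w_v'$ are at distance at least three in
$\Theta$, so
$$\psi(v)\in A(\St(w_v)\cap\St(w_v'))=A(K_v).$$
Apply Lemma~\ref{lem:pin} with $\iota$ the identity.
\end{proof}

\subsection{Embedding into mapping class groups and braid groups}

Call a multicurve \emph{thin} if exactly one component of its complement is not a
twice-punctured disc. That component is its \emph{exterior}. Every curve that does not belong
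to a thin multicurve cuts its exterior.

\begin{lemma}\label{lem:realize}
If $\xi(S)$ is large enough, then $\Lambda_0$ is the disjointness graph of a set $Z$ of
distinct curves in $S$, in such a way that every clique is thin.
\end{lemma}

\begin{proof}
Either the genus or the number of punctures is large.
In the first case, take an annulus for each vertex and plumb each non-adjacent pair once.
Glue a connected surface to all boundary components so as to obtain $S$.
Any disjoint family of core curves then has connected complement.

In the second case we first draw the vertices as arcs in a disc.
Draw the blockers as descending strands, so that for each $r$ the strands $[a,r]$ start next
to one another. Let the strands sort themselves by class, and then reverse the order of the
classes, without any crossing inside a class. Draw $x_r$ as an L-shaped arc whose horizontal
part crosses the tops of the strands $[a,r]$ and whose other part runs upwards.
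Draw $f$ as a horizontal arc above the strands, crossing all the $x_r$.
Two arcs meet exactly when the generators do not commute.

Put distinct punctures at the endpoints, and a puncture in each complementary region.
There are then no unpunctured bigons, so the arcs are in minimal position.
Let $Z$ consist of the boundaries of their regular neighbourhoods.
\end{proof}

Choose $\xi_0\geqslant4$ so large that, for $\xi(S)\geqslant\xi_0$, the lemma applies and the exterior of
each clique has complexity at least two and contains a handle or two punctures.

\begin{theorem}\label{main:mcg}
If $\xi(S)\geqslant\xi_0$, then some RAAG embeds in $\Mod(S)$ and all of its embeddings into
$\Mod(S)$ are wild.
\end{theorem}

\begin{proof}
We construct a frame out of curves.

\smallskip\noindent\emph{The curves $y_w$.}
For each $w\in W$ in turn, take a curve in the exterior of $K(w)$ that is non-separating there or
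bounds a twice-punctured disc. Let $y_w$ be its image under a high power of a pseudo-Anosov
map of this exterior. By (S3) we can arrange the following:
\begin{itemize}
\item each $y_w$ is thin, and the curves of $Z$ disjoint from it are exactly those of $K(w)$;
\item any two of the $y_w$ intersect;
\item $y_{w_v}$ and $y_{w_v'}$ fill the exterior of $K_v$.
\end{itemize}

\smallskip\noindent\emph{Rigid sets.}
Let $\X_0$ be a set from (S4) that contains a representative of each $\Mod(S)$-orbit of
vertices and of edges. Choose a finite symmetric generating set of $\Mod(S)$ that includes
generators for the stabilizer of each curve of $\X_0$, and an element taking $x$ to $x'$ for any
$x,x'\in\X_0$ in the same orbit. In the resulting Cayley graph, the set
$$\Pi(\gamma)=\{\,g\in\Mod(S):\gamma\in g\X_0\,\}$$
is connected for each curve $\gamma$, and it meets $\Pi(\gamma')$ if $\gamma'$ is disjoint from $\gamma$.
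Thus paths in the curve graph lift to paths in the Cayley graph that stay in the
corresponding sets $\Pi(\gamma)$.

Let $\X$ be a set from (S4) containing $\X_0$ and its images under all the generators.
Let $\X^+\supseteq\X$ be a finite set of curves that contains, for each $x\in\X$, two pants
decompositions whose only common curve is $x$.

\medskip\noindent\emph{Claim.}
\emph{There is a finite connected set $\Omega\subset\Mod(S)$ that meets every $\Pi(y_w)$, such that each
curve of $\Omega\X^+$ other than the $y_w$ intersects every curve of $Z$.}
\medskip

Let $\mathcal B$ be a ball in the curve graph containing all curves within distance
$\operatorname{diam}(\X^+)+1$ of $Z$. If $\gamma\notin\mathcal B$ and $g\in\Pi(\gamma)$, then every curve of $g\X^+$
intersects every curve of $Z$.

For each $w$, choose a curve $\gamma_w$ so far from $y_w$ that no curve at this distance from $y_w$ lies
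in $\mathcal B$. Choose a finite connected set $\Omega_w$ meeting $\Pi(y_w)$ and $\Pi(\gamma_w)$.
Let $\eta$ be pseudo-Anosov on the exterior of $y_w$, and replace $\Omega_w$ and $\gamma_w$ by their images
under a high power of $\eta$. This fixes $y_w$ and keeps $\gamma_w$ outside $\mathcal B$.
By (S3), every curve of $\Omega_w\X^+$ other than $y_w$ now intersects every curve of $Z$.
By (S5), the curves $\gamma_w$ can be joined by paths outside $\mathcal B$.
Let $\Omega$ be the union of the $\Omega_w$ and of lifts of these paths joining them.
This proves the claim.

\medskip
Let $\Phi$ be the disjointness graph of $\Omega\X^+$, with $Y_w=\{y_w\}$. This is a frame, and
$\Lambda$ is the disjointness graph of $Z\cup\Omega\X^+$.
By Lemma~\ref{lem:frame-inj} and (S1), the group $A(\Gamma)$ embeds in $\Mod(S)$, with image in the
pure mapping class group $\PMod(S)$.

Now let $\psi:A(\Gamma)\to\Mod(S)$ be any embedding, and let $y\in\Omega\X$.
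There are cliques $\sigma,\sigma'$ of $\Phi$ with $\xi(S)$ vertices each and $\sigma\cap\sigma'=\{y\}$.
The element $\psi(y)$ has infinite order and lies in a free abelian group of rank greater than one.
So its canonical reduction system contains some curve $\chi(y)$.
By (S2), a nonzero power of $T_{\chi(y)}$ lies in
$$\psi(A(\sigma))\cap\psi(A(\sigma'))=\langle\psi(y)\rangle.$$
After composing $\psi$ with a power map, each such $\psi(y)$ is a nonzero power of $T_{\chi(y)}$.

The map $\chi$ is injective because $\psi$ is, and it preserves disjointness because $\psi$ preserves
commutation. So on each $g\X$ with $g\in\Omega$ it agrees with an extended mapping class.
If $g$ and $g'$ are adjacent, then $g\X\cap g'\X$ contains $g\X_0$, which has trivial pointwise
stabilizer. Since $\Omega$ is connected, a single extended mapping class induces $\chi$.
After conjugating by it, we may assume that $\chi(y)=y$ for all $y$.

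For $v\in\Gamma_0$, the mapping class $\psi(v)$ now fixes $y_{w_v}$ and $y_{w_v'}$.
These fill the exterior of $K_v$, and the other complementary components of $K_v$ are
twice-punctured discs. Hence a power of $\psi(v)$ is a product of powers of twists about the curves
of $K_v$. Compose $\psi$ with one more power map, and apply Lemma~\ref{lem:pin} to the
homomorphism $\iota$ that sends each vertex of $\Lambda$ to its Dehn twist.
\end{proof}

\begin{theorem}\label{main:braid}
For each $n\geqslant\xi_0+2$, some RAAG embeds in $B_n$ and all of its embeddings into $B_n$ are wild.
\end{theorem}

\begin{proof}
Let $S$ be the sphere with $n+1$ punctures, so $\xi(S)=n-2$, and take $\Gamma$ from the previous proof.
The pure braid group is isomorphic to $\PMod(S)\times\Z$, so it contains $A(\Gamma)$.

Let $\psi:A(\Gamma)\to B_n$ be an embedding. After composing with a power map, we may write
$\psi=(\psi_1,\psi_2)$ with values in $\PMod(S)\times\Z$. The kernel of $\psi_1$ is central in $A(\Gamma)$.
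The only neighbours of $f$ are $y_{w_f}$ and $y_{w_f'}$, which are not adjacent, so no vertex of
$\Gamma$ is adjacent to all the others. Thus the centre is trivial and $\psi_1$ is injective.

By the previous proof and Lemma~\ref{lem:pin}, the wildness of $\psi_1$ is witnessed by conjugates of
one fixed power of $f$. The homomorphism $\psi_2$ is constant on these elements, so $\psi$ is wild.
\end{proof}

\begin{corollary}\label{cor:member}
Let $A$ and $H$ be the source and the target in Theorem~\ref{main:raag}, \ref{main:mcg} or
\ref{main:braid}. Every embedding into $H$ of a finite-index subgroup of $A$ is wild.
Its image has unsolvable membership problem, is not separable, and is not a virtual retract.
\end{corollary}

\begin{proof}
A finite-index subgroup of $A$ contains the image of a power map, which gives the first statement.
Both $A$ and $H$ have solvable word problem. If membership in the image were decidable, we could list
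its elements in a given ball of $H$, find their preimages by search, and so compute the distortion.
Finally, a finitely generated separable subgroup of a finitely presented group has solvable
membership problem, and a virtual retract is undistorted.
\end{proof}

\begin{thebibliography}{CLM12}

\bibitem[AL16]{AL16} J.~Aramayona and C.~J.~Leininger,
\emph{Exhausting curve complexes by finite rigid sets}, Pacific J. Math. 282 (2016).

\bibitem[AS13]{AS13} J.~Aramayona and J.~Souto,
\emph{A remark on homomorphisms from right-angled Artin groups to mapping class groups},
C. R. Math. Acad. Sci. Paris 351 (2013).

\bibitem[BBP26]{BBP26} S.~Bader, O.~Bensaid and H.~Petyt,
\emph{Quasiisometric embeddings between right-angled Artin groups: rigidity}, arXiv:2605.12300.

\bibitem[BLM83]{BLM83} J.~Birman, A.~Lubotzky and J.~McCarthy,
\emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. 50 (1983).

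\bibitem[CLM12]{CLM12} M.~Clay, C.~J.~Leininger and J.~Mangahas,
\emph{The geometry of right-angled Artin subgroups of mapping class groups},
Groups Geom. Dyn. 6 (2012).

\bibitem[Con72]{Con72} J.~H.~Conway, \emph{Unpredictable iterations},
Proc. 1972 Number Theory Conference, Univ. Colorado, Boulder.

\bibitem[CW07]{CW07} J.~Crisp and B.~Wiest,
\emph{Quasi-isometrically embedded subgroups of braid and diffeomorphism groups},
Trans. Amer. Math. Soc. 359 (2007).

\bibitem[Kaz26]{Kaz26} I.~Kazachkov,
\emph{The membership problem for right-angled Artin groups and mapping class groups},
arXiv:2611.37215.

\bibitem[KK13]{KK13} S.-h.~Kim and T.~Koberda,
\emph{Embedability between right-angled Artin groups}, Geom. Topol. 17 (2013).

\bibitem[KK14]{KK14} S.-h.~Kim and T.~Koberda,
\emph{An obstruction to embedding right-angled Artin groups in mapping class groups},
Int. Math. Res. Not. (2014).

\bibitem[KK15]{KK15} S.-h.~Kim and T.~Koberda,
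\emph{Anti-trees and right-angled Artin subgroups of braid groups}, Geom. Topol. 19 (2015).

\bibitem[Kob12]{Kob12} T.~Koberda,
\emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated
subgroups of mapping class groups}, Geom. Funct. Anal. 22 (2012).

\bibitem[Kun04]{Kun04} M.~Kunc,
\emph{Undecidability of the trace coding problem and some decidable cases},
Theoret. Comput. Sci. 310 (2004).

\bibitem[LL16]{LL16} E.-K.~Lee and S.-J.~Lee,
\emph{Path lifting properties and embedding between RAAGs}, J. Algebra 448 (2016).

\bibitem[MM99]{MM99} H.~Masur and Y.~Minsky,
\emph{Geometry of the complex of curves I}, Invent. Math. 138 (1999).

\bibitem[MM00]{MM00} H.~Masur and Y.~Minsky,
\emph{Geometry of the complex of curves II}, Geom. Funct. Anal. 10 (2000).

\bibitem[Min67]{Min67} M.~Minsky,
\emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

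\bibitem[Run21]{Run21} I.~Runnels,
\emph{Effective generation of right-angled Artin groups in mapping class groups},
Geom. Dedicata 214 (2021).

\bibitem[Ser89]{Ser89} H.~Servatius,
\emph{Automorphisms of graph groups}, J. Algebra 126 (1989).

\bibitem[Wri23]{Wri23} A.~Wright,
\emph{Spheres in the curve graph and linear connectivity of the Gromov boundary}, arXiv:2304.03004.

\end{thebibliography}

\end{document}
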